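\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbb{I}}
\newcommand{\acc}{\mathtt{acc}}
\newcommand{\rej}{\mathtt{rej}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\aR}{\mathsf{R}}
\newcommand{\aS}{\mathsf{S}}
\newcommand{\aK}{\mathsf{K}}

\title{Device recycling in quantum key distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

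\begin{document}
\maketitle

\begin{abstract}
Barrett, Colbeck and Kent observed that the untrusted devices of
device-independent quantum key distribution cannot simply be used twice. They
may remember one key and leak it while producing the next, if only by choosing
when to abort. These authors conjectured that a few isolated devices per player
can repair this. Whether devices can be reused with composable security has
remained open.

We show that two devices per player are enough. All of them may be malicious,
have unlimited quantum memory and receive messages from the adversary at any
time. Aborts are public, and each key may be used as soon as it is produced.
With $m \geq 2$ devices per player, our protocol runs for exponentially many
sessions with exponentially small error. Its rate is $1-1/m$ times that of the
standard single-use CHSH protocol, and it tolerates the same noise.

We also prove that no protocol can sustain more than $1-1/m$ bits of key per
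output bit of a player's $m$ devices. So two devices are necessary, and our
rate is optimal for every $m$ in the absence of noise.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that Alice and Bob want to generate a secret key with quantum devices
that were built by their adversary, Eve. They can do so by testing that the
devices violate a Bell inequality. This is known as \emph{device-independent
quantum key distribution} (DIQKD), and it has been proven secure even if the
devices keep a memory from one measurement to the
next~\cite{VV14,MS16,ARV19}.

These proofs cover one execution of the protocol. Barrett, Colbeck and
Kent~\cite{BCK13} showed that a second execution with the same devices can
destroy the secrecy of the first key. A device stores its old outputs and
encodes them in new ones, part of which are announced during the Bell test or
error correction. Even if these announcements are encrypted, the device can
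decide on which day to make the protocol abort, and the date carries a message.
To stay within the proofs, the players have to destroy their devices after
every key, or lock them away for good. Portmann and Renner list the reuse of
devices first among the open problems in their review of quantum cryptographic
security~\cite{PR22}.

A problem of the same shape arises in authentication. Wegman and
Carter~\cite{WC81} reuse one hash function for many messages and hide every tag
with a one-time pad. Portmann~\cite{Por14} pointed out that the decision to
accept or reject a message still leaks information about the hash function,
and proved that the scheme is composable nonetheless. Since the tags are
uniform whatever the recycled secret may be, the verdict is the only leak, and
the real and ideal systems can be compared separately for each verdict.

We apply this idea with the memory of the devices in the role of the recycled
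secret. We first arrange that the public messages of a successful execution are
uniform, whatever that memory contains. We then fix the sequence of verdicts
and compare the real and ideal systems on it. There is one new difficulty. A
hash function does not collaborate with the adversary, whereas a device does,
and it can choose its verdicts after hearing from her.

\subsection{Related work}

Barrett et al.~\cite{BCK13} propose two ways forward for a fixed pair of users.
The first is to give each player $m \geq 2$ isolated devices, hash the $m$ raw
keys together, and stop at the first abort. They conjecture that this is
secure. The second is to keep one device per player, bound the number of uses
in advance, and remove the few bits that an abort can leak by additional
privacy amplification. They leave its analysis open.

McKague and Sheridan~\cite{MS12} encrypt all device-dependent messages with
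pads obtained by hashing old key with a fresh seed. This doubles the cost of
error correction, and their analysis needs aborts to be hidden from Eve, which
is no longer the case when the devices starve the users of key. Our use of a
fresh seed to make a message uniform is related to theirs. Curty and
Lo~\cite{CL19} defeat memory attacks by redundancy, assuming that some of the
devices are honest. Jain and Kundu~\cite{JK21} and Tan~\cite{Tan23} tolerate
limited leakage during a single execution. Recent composable treatments of
device-independent protocols still exclude reuse explicitly~\cite{AKT26}. To
our knowledge, no protocol has been proven composable when all devices are
untrusted and are used again after a key has been released.

We borrow several tools. The entropy of a single Bell test is bounded by
Arnon-Friedman, Renner and Vidick~\cite{ARV19}, and we use the continuity of
Stinespring's dilation due to Kretschmann, Schlingemann and
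Werner~\cite{KSW08}. The way in which we combine raw keys is a form of
leakage-resilient storage~\cite{DDV10}. It rests on the facts that edges of an
expander look independent to parties who communicate little~\cite{INW94}, and
that spectral bounds of this kind survive shared
entanglement~\cite{CDNT98,KK10}.

\subsection{New results}

We give a protocol that produces a stream of keys from $m \geq 2$ devices per
player, and prove it secure in the Abstract Cryptography
framework~\cite{MR11} (Theorem~\ref{thm:main} and Corollary~\ref{cor:rate}).
The distinguisher receives each key as soon as it is generated, sees every
abort, and may send anything to any device, including the keys themselves. The
number of sessions may be exponential in their length. This confirms that the
first proposal of~\cite{BCK13} can be made composable. We do change its
classical post-processing, and Section~\ref{sec:combine} explains why ordinary
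linear hashing would not do.

We then show that the second proposal cannot be made composable, and that the
loss of rate in the first is unavoidable (Theorem~\ref{thm:converse}). Consider
any protocol in which Alice has $m$ devices that Eve can send messages to. Over
$T$ sessions it yields at most $1-1/m+2/\sqrt{T}$ bits of key per output bit of
these devices, provided that any initial key is shorter than one session's raw
data. For $m=1$ and no initial key, all sessions together give essentially no
more key than the device outputs in the first one.

Our positive result has the following limits. As in the conjecture
of~\cite{BCK13}, the devices are only used between honest players, and stay
shielded for as long as the keys matter. The players stop for good after $f$
failed executions, where $f$ is a parameter of their choice and the length of a
session is proportional to $f$. Some such bound is needed because of the abort
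attack. Finally, we correct errors with a random linear code and make no claim
about the efficiency of decoding.

\subsection{Device consumption}
\label{sec:consumption}

Let the honest devices win the CHSH game with probability
$\omega_0 \in (\frac34,\frac{2+\sqrt2}{4}]$ and disagree with probability
$e_0<\frac12$ on the inputs used for the key. The standard single-use
protocol~\cite{PAB09,ARV19} has asymptotic rate
\begin{equation}
\label{eq:alpha}
\alpha = g(\omega_0)-h(e_0), \qquad
g(\omega) = 1-h\Big(\tfrac12+\tfrac12\sqrt{16\omega(\omega-1)+3}\Big),
\end{equation}
where $h$ is the binary entropy. It consumes a new pair of devices for every
key. Our protocol consumes $m$ pairs in total and has rate $(1-1/m)\alpha$ per
entangled pair. This is positive whenever $\alpha$ is, so the tolerated error
rate of $7.1\%$ is unchanged. No message is encrypted, and no initial key is
needed once an authentic channel is given.

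\subsection{Structure of this paper}

Section~\ref{sec:tech} collects the known results that we use, and
Section~\ref{sec:model} defines the model. In Section~\ref{sec:run} we study
one execution on one pair of devices, and show that it can be replaced by a
system from which no information escapes unless it rejects. In
Section~\ref{sec:many} we build the key stream and prove its security. In
Section~\ref{sec:leak} we turn to attacks and obtain the matching upper bound
on the rate. The analysis of a single CHSH test is in
Appendix~\ref{app:chsh}.

\section{Technical preliminaries}
\label{sec:tech}

\subsection{Notation}

Logarithms are in base $2$. Hilbert spaces have finite but arbitrary dimension,
and $\tau$ denotes a uniform classical state. An \emph{effect} is an operator
$0 \leq M \leq \one$. An \emph{instrument} is a family of completely positive
maps whose sum preserves the trace. For an event $\Omega$ we write
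$\rho_{|\Omega}$ for the conditional state and
$\rho_{\wedge\Omega}=\Pr[\Omega]\rho_{|\Omega}$.

\subsection{Distance between channels}

Two channels are \emph{$\delta$-close} if
$\frac12\|\mathcal N_1-\mathcal N_2\|_\diamond \leq \delta$. Exchanging one for
the other at one step of an experiment changes the probability of any event by
at most $\delta$.

\begin{fact}[\cite{KSW08}, Theorem 1]
\label{fact:ksw}
Any two channels $\mathcal N_1,\mathcal N_2$ with the same input and output
spaces have isometric dilations $V_1,V_2$ with a common environment such that
$\|V_1-V_2\| \leq \sqrt{\|\mathcal N_1-\mathcal N_2\|_\diamond}$.
\end{fact}

\subsection{Hashing and character sums}

\begin{fact}[leftover hashing~\cite{Ren05}]
\label{fact:lhl}
Let $\rho_{AE}$ be a subnormalized state with $A \in \F_2^n$ classical, and
suppose that $\rho_{AE} \leq 2^{-\mu}\one_A \otimes \sigma_E$ for some state
$\sigma_E$. If $G \in \F_2^{k \times n}$ is an independent uniform matrix and
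$Z=GA$, then
$\frac12\|\rho_{ZGE}-\tau_Z\otimes\rho_{GE}\|_1 \leq \frac12\, 2^{(k-\mu)/2}$.
\end{fact}

\begin{fact}[Weil's bound, \cite{LN97}, Theorem 5.38]
\label{fact:weil}
If $P$ is a polynomial of odd degree $D$ over $\F_{2^u}$ and
$\mathrm{Tr}$ is the trace to $\F_2$, then
$\big|\sum_{a \in \F_{2^u}} (-1)^{\mathrm{Tr}\,P(a)}\big| \leq (D-1)2^{u/2}$.
\end{fact}

\section{Composable security with untrusted devices}
\label{sec:model}

\subsection{Resources}

\paragraph{The laboratories.} We use the setting of~\cite{BCK13}. Each player
has a trusted classical \emph{controller} with private randomness. The
controllers follow a common clock and are connected by an authentic channel,
which delivers their messages and gives Eve a copy.

Each player also has $m$ \emph{devices}. A device is an arbitrary quantum
system with memory. It takes classical inputs from its controller and answers
each with a bit, a missing answer being read as $0$. It also has an
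\emph{inlet}, through which Eve may send it any quantum register at any time.
This is how entanglement is distributed, including any that the devices share
with each other or with Eve at the outset. Each device is shielded, so nothing
leaves it except its answers. We call Alice's and Bob's $i$th devices together
\emph{line $i$}. We write $\aR$ for the resource made of the devices and the
authentic channel. Eve's interface consists of the inlets and her copy of the
public messages.

\paragraph{The key stream.} The ideal resource $\aK_{T,\ell}$ accepts two
commands at Eve's interface. On each of the first $T$ commands \texttt{next},
it outputs a fresh uniform $\ell$-bit key to both Alice and Bob. On the command
\texttt{stop}, it outputs $\bot$ to both and halts. It never outputs anything
to Eve.

\subsection{Security definition}

A \emph{distinguisher} is a system that connects to all three interfaces and
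outputs a bit. Let $\Delta(\aR,\aS)$ be the supremum, over all distinguishers,
of the difference between the probabilities of output $1$ with $\aR$ and with
$\aS$. A \emph{simulator} is a system attached to Eve's interface of the ideal
resource.

\begin{deff}[following \cite{MR11,PR22}]
\label{def:security}
A protocol $\pi$ for the two controllers is \emph{$\eps$-secure} if for every
choice of devices there is a simulator $\mathsf{Sim}$ with
\[ \Delta(\pi\aR,\ \aK_{T,\ell}\,\mathsf{Sim}) \leq \eps. \]
It is \emph{$\eps$-complete} if, with the honest devices and the honest source
of entanglement at Eve's interface, both players output the same $T$ keys with
probability at least $1-\eps$.
\end{deff}

The keys of an $\eps$-secure protocol can replace ideal keys in any
application, at the cost of an error $\eps$~\cite{MR11}. This holds while the
devices are still running. The simulator that we construct uses the devices as
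black boxes, whereas our attacks succeed even if it depends on them
arbitrarily.

\section{One run on one line}
\label{sec:run}

\subsection{Quiet runs}

Our building block is one execution of a DIQKD protocol on one line, which we
call a \emph{run}. The controllers first query the two devices and publish
nothing until the last answer has been read. They then publish
\begin{itemize}
\item their coins $R$, whose distribution $p$ does not depend on the devices or
  their state,
\item a message $C \in \{0,1\}^c$, and
\item a verdict $F \in \{\acc,\rej\}$.
\end{itemize}
If $F=\acc$ they keep strings $W_A,W_B \in \{0,1\}^w$, and otherwise
$W_A=W_B=\bot$.

Eve learns nothing while the devices are being queried, so whatever she sends
during that time may as well be prepared at the start, as one register $Q$.
What she sends later in the run cannot affect its outcome, and we count it as
sent afterwards. A run is therefore a channel $\cM : LQ \to OL'$, where $L$ and
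$L'$ are the memory of the line before and after, and $O=(R,F,C,W_A,W_B)$ is
classical. We write $\cM_O=\tr_{L'}\circ\cM$.

Let $\Theta$ be the map on $O$ that does nothing if $F=\rej$, and otherwise
overwrites $(C,W_A,W_B)$ with $(C',W',W')$ for fresh uniform strings $C'$ and
$W'$.

\begin{deff}
\label{def:quiet}
A run is \emph{$\delta$-quiet} if, for all devices, $\cM_O$ and
$\Theta\circ\cM_O$ are $\delta$-close.
\end{deff}

This is the usual security criterion of single-use DIQKD with one addition:
upon acceptance, the public message has to be uniform too. It thus plays the
part of the padded tag in~\cite{Por14}. The addition costs no rate, because the
error correction message and the key can be taken to be two parts of one hash
value. We prove the following in Appendix~\ref{app:chsh}.

\begin{prop}
\label{prop:chsh}
Let the honest devices behave independently and identically in every round,
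with $\alpha>0$ in Eq.~\eqref{eq:alpha}. For every $\eta>0$ there is a
$\kappa>0$ such that for all large $n$ there is a $2^{-\kappa n}$-quiet run
with $n$ rounds, $c \leq n$ and $w \geq (\alpha-\eta)n$, which rejects the
honest devices with probability at most $2^{-\kappa n}$.
\end{prop}

\subsection{Normal form}

Definition~\ref{def:quiet} discards the memory $L'$. This memory is strongly
correlated with $C$ and $W_A$, and we have to keep track of it if the devices
are used again. The next lemma does this by reversing the direction in which
information flows. We may pretend that $C$ and $W_A$ are drawn outside the line
and handed to it.

\begin{deff}
\label{def:normal}
A channel $LQ \to OL'$ is in \emph{normal form} if it acts as follows. Draw
independently $r$ according to $p$, and $x \in \{0,1\}^c$ and
$v \in \{0,1\}^w$ uniformly. Apply to $LQ$ an instrument
$\{\cJ^{r,x,v}_z\}_z$ with outcomes $z \in \{\acc\}\cup\{0,1\}^c$. Output
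$O=(r,\acc,x,v,v)$ if $z=\acc$, and $O=(r,\rej,z,\bot,\bot)$ otherwise.
\end{deff}

\begin{lem}
\label{lem:normal}
For all devices, a $\delta$-quiet run is $\sqrt{2\delta}$-close to a channel in
normal form.
\end{lem}

The proof has two steps. Continuity of the dilation lets us adjust the memory
so that the classical output is exactly $\Theta\circ\cM_O$. The probability of
acceptance then no longer depends on $x$ and $v$, so these can be drawn first.

\begin{proof}
By Fact~\ref{fact:ksw}, $\cM_O$ and $\Theta\circ\cM_O$ have dilations
$V_1,V_2 : LQ \to OH$ with $\|V_1-V_2\| \leq \sqrt{2\delta}$. The channel $\cM$
extends $\cM_O$. By the uniqueness of dilations, it therefore consists of $V_1$
followed by some channel $\mathcal D : H \to L'$. Let $\widetilde\cM$ consist
of $V_2$ followed by $\mathcal D$ and a measurement of $O$ in the classical
basis. This measurement leaves $\cM$ unchanged, and the trace distance between
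two pure states is at most their Euclidean distance. Hence $\widetilde\cM$ is
$\sqrt{2\delta}$-close to $\cM$, and
$\tr_{L'}\circ\widetilde\cM=\Theta\circ\cM_O$.

Write $\widetilde\cM=\sum_o |o\rangle\!\langle o| \otimes \widetilde\cM_o$. The
effect of $\widetilde\cM_o$ is that of the outcome $o$ in $\Theta\circ\cM_O$.
By the definition of $\Theta$, these effects have the form
\[
p(r)\,2^{-c-w}E_r \ \text{ for } o=(r,\acc,x,v,v), \qquad
p(r)\,E_{r,z} \ \text{ for } o=(r,\rej,z,\bot,\bot),
\]
and vanish for all other $o$. Since $R$ has distribution $p$ on every input
state, $E_r+\sum_z E_{r,z}=\one$ whenever $p(r)>0$. So the maps
\[
\cJ^{r,x,v}_{\acc}=\frac{2^{c+w}}{p(r)}\,\widetilde\cM_{(r,\acc,x,v,v)},
\qquad
\cJ^{r,x,v}_{z}=\frac{1}{p(r)}\,\widetilde\cM_{(r,\rej,z,\bot,\bot)}
\quad (z \in \{0,1\}^c)
\]
form an instrument for every $(r,x,v)$. Averaging over $(r,x,v)$ as in
Definition~\ref{def:normal} gives back $\widetilde\cM$.
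\end{proof}

\section{Recycling devices for many sessions}
\label{sec:many}

\subsection{Combining the lines}
\label{sec:combine}

A line in normal form knows its own strings, hears everything that Eve knows,
and can reply with a few bits by causing a rejection. The key has to look
uniform to $m$ such parties, even when they are shown the key.

A linear hash function does not achieve this, however short its output. Suppose
that a key bit equals $\beta_1\oplus\dots\oplus\beta_m$, where Alice's $i$th
device can compute $\beta_i$ from its own record and the public messages. Eve
guesses the $\beta_i$ at random, and tells each device to sabotage the next
session unless her guess for its bit is right. With probability $2^{-m}$ none
of them does, and then she knows the key bit.

We use a nonlinear function instead. For integers $u \geq 1$ and $d \geq 2$,
let $\G=\F_{2^u}^d$ and define $\phi : \G \to \F_{2^u}^{d-1}$ by
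\[
\phi(a_1,\dots,a_d)=\big(a_2+a_1^3,\ a_3+a_1^5,\ \dots,\ a_d+a_1^{2d-1}\big).
\]
Every fibre of $\phi$ is a translate of
$S=\{(a,a^3,\dots,a^{2d-1}) : a \in \F_{2^u}\}$. On $S$, a nontrivial character
$\chi$ of the additive group $\G$ equals $(-1)^{\mathrm{Tr}\,P(a)}$ for a
polynomial $P$ of odd degree at most $2d-1$. By Fact~\ref{fact:weil},
\begin{equation}
\label{eq:bias}
\Big|\E_{y \in S}\,\chi(y)\Big| \leq \lambda := (2d-2)\,2^{-u/2}.
\end{equation}
From strings $y_1,\dots,y_m \in \G$ we compute the key
\[
\Phi(y_1,\dots,y_m)=\big(\phi(y_1+y_2),\dots,\phi(y_1+y_m)\big),
\]
which has $\ell=(m-1)(d-1)u$ bits. For $y_1,\dots,y_m \in \G^t$ we write
$\Phi^t$ for the map that applies $\Phi$ in each of the $t$ coordinates.

\begin{lem}
\label{lem:mix}
Let $Y_1,\dots,Y_m$ be independent and uniform on $\G^t$. Then $\Phi^t(Y)$ is
uniform. Let $\sigma$ be a subnormalized state on $Q_1 \cdots Q_m$, let
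$M_i(y)$ be an effect on $Q_i$ for each $i$ and $y \in \G^t$, and put
$J=\tr\big[\sigma\, M_1(Y_1)\otimes\dots\otimes M_m(Y_m)\big]$. Then for every
$k$,
\[
\big|\,\E[J \mid \Phi^t(Y)=k]-\E[J]\,\big| \leq (m-1)\lambda .
\]
\end{lem}

\begin{proof}
The variables $Y_1$ and $D_i=Y_1+Y_i$, $i \geq 2$, are independent and uniform.
All fibres of $\phi$ have the same size, so $\Phi^t(Y)$ is uniform. Given
$\Phi^t(Y)=k$, these variables are still independent, $Y_1$ is uniform, and
each $D_i$ is uniform on a translate of $S^t$. From now on $D_i$ has this
conditional distribution. A nontrivial character $\chi$ of $\G^t$ is a product
of characters of $\G$, at least one of them nontrivial. So
Eq.~\eqref{eq:bias} gives $|\E\chi(D_i)| \leq \lambda$.

Let $\bar M_i(y)=\E\, M_i(y+D_i)$ and $\mu_i=\E_y M_i(y)$, where $y$ is uniform.
Let $\psi$ be a purification of $\sigma$, so that $\|\psi\| \leq 1$. The
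difference that we have to bound is
\[
\E_y \Big\langle\psi\Big|\, M_1(y)\otimes
\Big(\bigotimes_{i\geq2}\bar M_i(y)-\bigotimes_{i\geq2}\mu_i\Big)
\Big|\psi\Big\rangle .
\]
Replacing the $\bar M_i(y)$ by $\mu_i$ one at a time turns it into a sum of
$m-1$ terms
$\E_y\langle\psi|N_i(y)\otimes(\bar M_i(y)-\mu_i)|\psi\rangle$, with
$\|N_i(y)\|\leq1$. By the Cauchy--Schwarz inequality, the square of such a term
is at most $\E_y\|(\bar M_i(y)-\mu_i)\psi\|^2$. Expand the vector-valued
function $M_i(y)\psi=\sum_\chi \chi(y)\psi_\chi$ in characters. Then
\[
(\bar M_i(y)-\mu_i)\psi=\sum_{\chi\neq1}\chi(y)\,\E[\chi(D_i)]\,\psi_\chi ,
\]
and Parseval's identity gives
\[
\E_y\|(\bar M_i(y)-\mu_i)\psi\|^2
\leq \lambda^2\sum_\chi\|\psi_\chi\|^2
=\lambda^2\,\E_y\|M_i(y)\psi\|^2\leq\lambda^2 . \qedhere
\]
\end{proof}

Note that the bound does not grow with $t$. This will let us treat all sessions
at once.

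\subsection{Real and ideal systems}

Fix a run, and positive integers $m \geq 2$, $b$, $f$ and $T$ with
$du \leq bw$. Time is divided into slots, and one run takes place in each. The
protocol $\pi$ consists of $T$ sessions of the following form.
\begin{enumerate}
\item For $i=1,\dots,m$ in turn, repeat the run on line $i$ until $b$ runs have
  been accepted.
\item Each player concatenates the $b$ strings obtained from line $i$, and
  reads the first $du$ bits as an element $y_i \in \G$.
\item Each player outputs the key $\Phi(y_1,\dots,y_m)$.
\end{enumerate}
As soon as the total number of rejected runs since the start of the first
session reaches $f$, both players output $\bot$ and never use the devices
again. The protocol thus takes at most
\[ N = mbT+f \]
slots. The case $f=1$ is the policy suggested in~\cite{BCK13}.

The simulator $\mathsf{Sim}$ runs the devices and both controllers internally.
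It connects their inlets and public messages to the outside. Whenever the
controllers output keys, it discards them and sends \texttt{next} to
$\aK_{T,\ell}$. If they output $\bot$, it sends \texttt{stop}.

\subsection{Security}

\begin{thm}
\label{thm:main}
If the run is $\delta$-quiet, the protocol $\pi$ is $\eps$-secure with
\[
\eps = 2N\sqrt{2\delta}+(m-1)(2d-2)\,2^{-u/2}\,(1+N2^c)^f .
\]
\end{thm}

We first put every run in normal form. After this, the only information that
leaves the lines is the list of rejected runs and their messages. For a fixed
list, the lines do not communicate at all, and they merely perform a product
measurement on what the distinguisher sent them. Lemma~\ref{lem:mix} bounds the
difference between the real and ideal systems for that list, and we sum over
all lists.

\begin{proof}
Fix the devices and a distinguisher, which we may assume to give its output
after the protocol has ended. In each slot, one line undergoes a run, and each
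of the others applies a channel to its own memory and inlets. For every line
and slot, replace the run by the channel given by Lemma~\ref{lem:normal}. Do
this in the real system and also inside the simulator. At most $N$ runs take
place, so in each of the two experiments the probability of output $1$ changes
by at most $N\sqrt{2\delta}$. Call the new probabilities $P_{\rm real}$ and
$P_{\rm ideal}$.

\emph{Patterns.} The values $(r_j,x_j,v_j)$ used in slot $j$ can be drawn in
advance for all $j \leq N$. Write $\xi=(r_j,x_j)_j$ and $\mathbf v=(v_j)_j$.
Let the \emph{pattern} $\mathbf z=(z_1,z_2,\dots)$ be the sequence of all
instrument outcomes until the protocol ends. A pattern is determined by the
list of pairs $(j,z_j)$ with $z_j\neq\acc$, and this list has at most $f$
entries. Hence there are at most $(1+N2^c)^f$ patterns.

Fix a pattern $\mathbf z$. It determines which line is run in each slot and the
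number $t$ of completed sessions. It also determines which bits of $\mathbf v$
make up the strings $y_i \in \G^t$ that line $i$ contributes to these sessions.
These bits belong to slots in which line $i$ is run. The distinguisher receives
public messages, which are functions of $(\mathbf z,\xi)$, and keys
$k \in \{0,1\}^{t\ell}$, which are the same for both players. In the real
system $k=\Phi^t(y)$. In the ideal system $k$ consists of the first $t$ of $T$
uniform keys, which can also be drawn in advance.

\emph{Factorization.} Run the distinguisher alone, feeding it the messages and
keys specified by $(\mathbf z,\xi,k)$. Collect all registers that it sends to
line $i$ in a system $Q_i$. Let $\sigma_{\mathbf z,\xi,k}$ be the subnormalized
state of $Q_1\cdots Q_m$ on the event that it outputs $1$.

Likewise, run line $i$ alone on $Q_i$, with the schedule specified by
$\mathbf z$ and the instruments specified by $(\xi,\mathbf v)$. Let
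$M_i(\mathbf z,\xi,\mathbf v)$ be the effect on $Q_i$ of the event that all its
outcomes agree with $\mathbf z$. It depends on $\mathbf v$ only through the
slots in which line $i$ is run.

Once $(\mathbf z,\xi,\mathbf v,k)$ is fixed, the joint experiment is a fixed
sequence of completely positive maps. No register passes from a line to the
distinguisher or to another line, so all maps of the distinguisher can be moved
to the front. Hence, given the values drawn in advance, the probability that
the pattern is $\mathbf z$ and the output is $1$ equals
\[
\tr\Big[\sigma_{\mathbf z,\xi,k}\bigotimes_{i}M_i(\mathbf z,\xi,\mathbf v)\Big].
\]
Now average over the bits of $\mathbf v$ that are not part of any $y_i$. Each of
them affects at most one $M_i$, so the result is again a product, of effects
$M_i(\mathbf z,\xi,y_i)$. Put
$J_{\mathbf z,\xi,k}(y)=\tr\big[\sigma_{\mathbf z,\xi,k}\bigotimes_i
M_i(\mathbf z,\xi,y_i)\big]$. With $k$ and $Y$ uniform and independent, we
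obtain
\begin{align*}
P_{\rm ideal}&=\sum_{\mathbf z}\E_\xi\,\E_k\,\E_Y\big[J_{\mathbf z,\xi,k}(Y)\big],\\
P_{\rm real}&=\sum_{\mathbf z}\E_\xi\,\E_Y\big[J_{\mathbf z,\xi,\Phi^t(Y)}(Y)\big]
=\sum_{\mathbf z}\E_\xi\,\E_k\,
\E_Y\big[J_{\mathbf z,\xi,k}(Y)\,\big|\,\Phi^t(Y)=k\big],
\end{align*}
where the last step uses that $\Phi^t(Y)$ is uniform. The terms with $t=0$
coincide. By Lemma~\ref{lem:mix}, every other pattern contributes at most
$(m-1)\lambda$ to the difference. Thus
$|P_{\rm real}-P_{\rm ideal}|\leq(m-1)\lambda(1+N2^c)^f$.
\end{proof}

The cost of the leak is paid once per session, through the size of $u$. It
becomes negligible for the rate when $d$ is large and a session contains
sufficiently many runs.

\begin{cor}
\label{cor:rate}
Let $m\geq2$, $\alpha>0$ and $\eta>0$. There are constants $b_0$ and
$\kappa'>0$ such that the following holds for all large $n$ and all
$1\leq f,T\leq2^{\kappa'n}$. There is a protocol with $T$ sessions, each
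consisting of $b=b_0f$ accepted runs of $n$ rounds on each line, that is
$2^{-\kappa'n}$-secure and $2^{-\kappa'n}$-complete and has rate
\[
\frac{\ell}{mbn}\geq\Big(1-\frac1m\Big)\alpha-\eta .
\]
\end{cor}

\begin{proof}
We may assume $\eta<\alpha$. Take the run of Proposition~\ref{prop:chsh} for
$\eta/3$, so that $w\geq\alpha n/2$. Set
\[
d=\lceil3/\eta\rceil,\qquad b_0=\lceil12d/\alpha\rceil,\qquad
u=\lfloor bw/d\rfloor,\qquad \kappa'=\min(\kappa,1)/10 .
\]
Then $u\geq6fn$ and $N\leq(mb_0+1)2^{2\kappa'n}$, and so $1+N2^c\leq2^{2n}$ for
large $n$. The first term in Theorem~\ref{thm:main} is $O(2^{-3\kappa'n})$, and
the second is at most $2md\,2^{-fn}$.

With honest devices, a run is rejected with probability at most
$2^{-\kappa n}$. By quietness, it is accepted with $W_A\neq W_B$ with
probability at most $2^{-\kappa n}$. So the protocol is
$2N2^{-\kappa n}$-complete. Finally,
\[
\frac{\ell}{mbn}=\Big(1-\frac1m\Big)\frac{(d-1)u}{bn}
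\geq\Big(1-\frac1m\Big)\Big(1-\frac1d\Big)\Big(\frac wn-\frac d{bn}\Big),
\]
which is at least $(1-1/m)\alpha-\eta$ for large $n$.
\end{proof}

\section{Leakage through a single abort}
\label{sec:leak}

Our protocol gives up the output of one line out of $m$. We now show that every
protocol has to. The attack is a form of the abort attack of~\cite{BCK13}, but
the device transmits only one bit: whether a string shown to it could be the
key.

In this section the protocol is arbitrary. The controllers may share an initial
uniform key of $s$ bits, unknown to the devices, and may interact in any way.
Bob may have any equipment, trusted or not. Alice has $m\geq1$ devices, and in
each session she reads at most $n_i$ bits from the $i$th one. Unless the
players stop, each session ends with the output of an $\ell$-bit key, before
the next one begins. We order the devices so that $n_1$ is largest, and write
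\[
\nu=n_2+\dots+n_m .
\]
Apart from supplying the honest states, the attack uses an inlet only once, to
send a classical message between two sessions.

\begin{thm}
\label{thm:converse}
Suppose that $\ell>\nu$, and let $t=\lceil(s+16)/(\ell-\nu)\rceil$. If
\[
T(\ell-\nu)\geq s+tn_1+16 ,
\]
then the protocol is not both $\frac15$-secure and $\frac15$-complete.
\end{thm}

The first $t$ keys are too long to be unpredictable for device~$1$, so it can
recognize them. All $T$ keys together are too long to be produced without its
continued help, so it can report what it has found by ceasing to work. Both
statements follow from the next lemma, whose proof bounds the real distribution
pointwise by a simpler one. A player's \emph{view} consists of everything that
the controller has drawn or received.

\begin{lem}
\label{lem:list}
Consider an execution in which Eve's actions do not depend on the output keys.
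Let $\Pi$ consist of the public messages and, optionally, the time-stamped
inputs and answers of Alice's device~$1$. Suppose that Alice reads at most $a$
bits from her devices that are not recorded in $\Pi$, not counting answers that
these devices are programmed to set to $0$. Let $K_A$ and $K_B$ be functions of
Alice's and Bob's views. Then there are sets $\cL(\Pi)$ of size at most
$2^{s+a+8}$ such that
\[
\Pr[K_A=K_B\notin\cL(\Pi)]\leq2^{-8}.
\]
\end{lem}

\begin{proof}
Define a second experiment as follows. Alice's copy of the initial key is
replaced by an independent uniform string. Her unrecorded devices are
disconnected from her controller. Each of their counted answers is replaced by
a fair coin, and the others by $0$. Let $P$ and $P'$ be the distributions of
the pair of views in the original and the second experiment.

Fix a pair of views that has positive probability under $P$. This fixes all
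public messages. Under either distribution, the probability is a product of
three factors, which come from the private coins, the initial keys and the
measurement outcomes. The first factor is the same in both cases. The second is
$2^{-s}$ for $P$ and $2^{-2s}$ for $P'$. The third is $\tr[\sigma M]$ for $P$.
Here $\sigma$ is the subnormalized state sent into the unrecorded devices, on
the event that all other outcomes are as fixed, and $M\leq\one$ is the effect
of these devices. For $P'$ the third factor is at least $2^{-a}\tr\sigma$.
Hence $P\leq2^{s+a}P'$.

In the second experiment, everything that passes between Alice's classical
controller and the rest of the world is contained in $\Pi$. So the two views
are independent given $\Pi$. Let $\cL(\Pi)$ be the set of $k$ with
$P'(K_A=k\mid\Pi)>2^{-s-a-8}$. It has at most $2^{s+a+8}$ elements, and by
independence $P'(K_A=K_B\notin\cL(\Pi))\leq2^{-s-a-8}$. The claim follows from
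$P\leq2^{s+a}P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Assume that the protocol is $\eps$-secure and $\eps$-complete. The hypothesis
implies $T\geq t$. Let $\Gamma$ be the event that both players output $T$ keys
and that these agree. Throughout the proof, the distinguisher runs the honest
source, and all devices other than Alice's device~$1$ are honest. We say that
device~$1$ \emph{dies} if it is honest during the first $t$ sessions and
answers $0$ from then on.

Suppose first that it always dies. Apply Lemma~\ref{lem:list} to the
concatenation of all $T$ keys, with $\Pi$ the public messages and
$a=tn_1+T\nu$. By hypothesis $T\ell\geq s+a+16$, so $\cL(\Pi)$ contains at most
a fraction $2^{-8}$ of all strings of length $T\ell$. A distinguisher can test
whether $\Gamma$ occurs and the keys lie in $\cL(\Pi)$. In the ideal system the
keys are uniform and independent of $\Pi$, so this happens with probability at
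most $2^{-8}$. In the real system it happens with probability at least
$\Pr[\Gamma]-2^{-8}$. Therefore
\begin{equation}
\label{eq:dead}
\Pr\nolimits_{\rm dies}[\Gamma]\leq\eps+2^{-7}.
\end{equation}

Next, apply Lemma~\ref{lem:list} to the first $t$ keys of the honest execution.
This time let $\Pi$ contain the public messages and the record of device~$1$ up
to the end of session $t$, and take $a=t\nu$. Since $t\ell\geq s+a+16$, we
obtain sets $\cL'(\Pi)$ that contain at most a fraction $2^{-8}$ of all strings
of length $t\ell$.

We now program device~$1$ as follows. It is honest for $t$ sessions and stores
its record. It then receives through its inlet the public messages and a string
$k^*$. If $k^*\in\cL'(\Pi)$ it remains honest, and otherwise it dies. Consider
two distinguishers, both of which output $1$ if $\Gamma$ occurs. The first
sends Alice's first $t$ keys as $k^*$. The second sends a uniform string.

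In the real system, the first distinguisher sees $\Gamma$ whenever the honest
execution would have produced $\Gamma$ with $k^*\in\cL'(\Pi)$. This has
probability at least $1-\eps-2^{-8}$. For the second distinguisher, the device
remains honest with probability at most $2^{-8}$. By Eq.~\eqref{eq:dead},
$\Gamma$ then has probability at most $2^{-8}+\eps+2^{-7}$.

In the ideal system, $k^*$ is in both cases uniform and independent of
everything that the simulator has seen. So $\Gamma$ has the same probability
for the two distinguishers, whatever the simulator does. Their probabilities in
the real system can thus differ by at most $2\eps$. This gives
$1-2\eps-2^{-6}\leq2\eps$, and hence $\eps>1/5$.
\end{proof}

\begin{cor}
\label{cor:converse}
Let $n=n_1+\dots+n_m\geq s+16$ and $T\geq2$. Every $\frac15$-secure and
$\frac15$-complete protocol satisfies
\[
\frac{\ell}{n}<1-\frac1m+\frac{2}{\sqrt T}.
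\]
If moreover $m=1$, $s=0$ and $\ell\geq16$, then $T\ell<n+16$.
\end{cor}

\begin{proof}
We have $\nu\leq(1-1/m)n$. If the first claim failed, we would have
$\ell-\nu\geq2n/\sqrt T$ and $t\leq\sqrt T/2+1$. Then
$s+16+tn_1\leq n(2+\sqrt T/2)\leq2n\sqrt T\leq T(\ell-\nu)$, which contradicts
Theorem~\ref{thm:converse}. For the second claim, apply the theorem with
$\nu=0$ and $t=1$.
\end{proof}

Noiseless CHSH devices have $\alpha=1$ and return one bit per round. So
Corollary~\ref{cor:rate} with $f=1$ meets Corollary~\ref{cor:converse}: in the
limit of many long sessions, the best rate that can be sustained with $m$
recycled devices is exactly $1-1/m$.

\appendix

\section{A quiet run from the CHSH game}
\label{app:chsh}

We prove Proposition~\ref{prop:chsh}. The CHSH game is won if the XOR of the
answers equals the product of the inputs. We rely on the following asymptotic
form of the CHSH entropy bound of Arnon-Friedman, Renner and Vidick, with their
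optional symmetrization step left out. Recall that
$H^\theta_{\min}(A|E)_\rho\geq\mu$ means that some subnormalized $\tilde\rho$
within purified distance $\theta$ of $\rho$ satisfies
$\tilde\rho\leq2^{-\mu}\one_A\otimes\sigma_E$ for a state $\sigma_E$.

\begin{fact}[\cite{ARV19}, Section 4]
\label{fact:arv}
For every $\gamma\in(0,1)$ and $\omega\in(\frac34,\frac{2+\sqrt2}4)$ there is a
$\zeta>0$ with the following property. Let any two devices with memory be
queried in $n'$ sequential rounds. Each round is independently a test with
probability $\gamma$. In a test the inputs are uniform in $\{0,1\}^2$, and
otherwise they are $(0,2)$. Let $X$ be the list of all inputs and $A$ the list
of Alice's answers. Let $B$ be the list of Bob's answers, with those outside
the tests replaced by $\bot$. Let $E$ be any system initially entangled with
the devices, and let $\Omega$ be the event that at least $\omega\gamma n'$
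tests are won. Then for every $\theta\in(0,\frac12)$, either
$\Pr[\Omega]\leq\theta$ or
\[
H^\theta_{\min}(AB|XE)_{\rho_{|\Omega}}\geq
g(\omega)n'-\zeta\sqrt{n'\log(1/\theta)} .
\]
\end{fact}

\paragraph{The run.} Fix $\omega\in(\frac34,\omega_0)$, $e\in(e_0,\frac12)$ and
a small $\beta>0$, and set
\begin{gather*}
\gamma=\frac{\beta^2}{\beta^2+(1-\beta)^2},\qquad
n'=\lfloor(1-3\beta)n\rfloor,\\
c=\lceil(h(e)+2\gamma+\beta)n'\rceil,\qquad
w=\lfloor(g(\omega)-h(e)-4\gamma-4\beta)n'\rfloor .
\end{gather*}
We take $\omega$, $e$ and $\beta$ close enough to $\omega_0$, $e_0$ and $0$
that $c\leq n$ and $w\geq(\alpha-\eta)n$ for large $n$.

\begin{enumerate}
\item In each of $n$ rounds, each player independently marks the round with
  probability $\beta$. A player who has marked it gives the device a uniform
  bit as input. Otherwise Alice inputs $0$ and Bob inputs $2$.
\item They publish their marks and inputs, and Alice publishes a uniform matrix
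  $G\in\F_2^{(c+w)\times n'}$. These are the coins $R$. A round is \emph{kept}
  if both players or neither marked it, and it is a \emph{test} if both did.
  Only the first $n'$ kept rounds are used.
\item Let $A\in\F_2^{n'}$ be Alice's answers in the used rounds, or $0$ if
  fewer than $n'$ rounds were kept. She computes $(C,W_A)=GA$ and publishes
  $C$.
\item Bob forms a set $\cB$ of candidates for $A$. It is empty if fewer than
  $n'$ rounds were kept, or if more than $2\gamma n'$ used rounds are tests.
  Otherwise it consists of the strings that would win at least
  $\omega\gamma n'$ tests against his answers, and differ from his answers in
  at most $en'$ of the other used rounds.
\item If $Ga$ begins with $C$ for some $a\in\cB$, Bob takes the first such $a$,
  lets $W_B$ be the rest of $Ga$, and publishes $\acc$. Otherwise he publishes
  $\rej$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:chsh}]
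Let $\Omega'$ be the event $A\in\cB$. It does not depend on $G$, and Bob
accepts whenever it occurs. A round is kept with probability at least
$1-2\beta$, and a kept round is a test with probability $\gamma$. So for honest
devices, Hoeffding's inequality shows that $\Omega'$ fails with probability
$2^{-\Omega(n)}$.

Now fix arbitrary devices and an arbitrary state of $LQ$ and a reference system
$E$. Consider the idealized run that accepts exactly when $\Omega'$ occurs, and
then sets $W_B=W_A$. It differs from the real run only if some
$a\in\cB\setminus\{A\}$ has the same first $c$ hash bits as $A$. The matrix $G$
is independent of $A$ and $\cB$, and $|\cB|\leq2^{(h(e)+2\gamma)n'}$. So this
has probability at most $2^{-\beta n'}$. The real run is therefore
$(\delta'+2\cdot2^{-\beta n'})$-quiet, if $\delta'$ is an upper bound on
\begin{equation}
\label{eq:secrecy}
\tfrac12\big\|\rho_{ZRE\wedge\Omega'}-\tau_Z\otimes\rho_{RE\wedge\Omega'}\big\|_1 ,
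\qquad Z=GA,
\end{equation}
for all devices and input states.

To bound Eq.~\eqref{eq:secrecy}, we condition on the set of kept rounds, and on
the marks and inputs of all unused rounds. If fewer than $n'$ rounds are kept,
$\Omega'$ is impossible. Otherwise the devices could perform the unused rounds
internally, and the used rounds are distributed as in Fact~\ref{fact:arv}. Note
that $\Omega'\subseteq\Omega$. Take $\theta=2^{-(\beta/\zeta)^2n'}$. If
$\Pr[\Omega]\leq\theta$, the distance is at most $\theta$. If not, there is a
$\tilde\rho_{ABXE}$ within purified distance $\theta$ of $\rho_{|\Omega}$ such
that
\[
\tilde\rho_{ABXE}\leq2^{-(g(\omega)-\beta)n'}\,\one_{AB}\otimes\sigma_{XE}.
\]

Add to $\rho_{|\Omega}$ a flag that records whether $\Omega'$ occurs. By
Uhlmann's theorem, $\tilde\rho$ has an extension to this flag at the same
purified distance. In both states, measure the classical registers, and project
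onto the event that the flag is set, that there are at most $2\gamma n'$ tests,
and that $B$ equals $\bot$ exactly outside the tests. Then discard the flag and
$B$. These operations do not increase the purified distance, which is an upper
bound on the trace distance~\cite{Tom16}. They take $\rho_{|\Omega}$ to
$\rho_{AXE\wedge\Omega'}/\Pr[\Omega]$. After the projection $B$ has at most
$2^{2\gamma n'}$ possible values for each value of $X$. So the image
$\hat\rho$ of $\tilde\rho$ satisfies
\[
\hat\rho_{AXE}\leq2^{-(g(\omega)-\beta-2\gamma)n'}\,\one_A\otimes\sigma'_{XE},
\]
where $\sigma'$ is $\sigma$ with $X$ measured.

We have $c+w\leq(g(\omega)-2\gamma-3\beta)n'+1$. By Fact~\ref{fact:lhl}, the
hash $Z$ is within $2^{-\beta n'}$ of uniform and independent of $GXE$ in the
state $\hat\rho$. Using the triangle inequality twice and multiplying by
$\Pr[\Omega]\leq1$, we find that Eq.~\eqref{eq:secrecy} is at most
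$2\theta+2^{-\beta n'}$. This bound is preserved when we average over the
values on which we conditioned. The run is thus
$(2\theta+3\cdot2^{-\beta n'})$-quiet, and this quantity is $2^{-\Omega(n)}$.
\end{proof}

\end{document}
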